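# Collapse of Small $H^2$ Data in a Reflecting Cavity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a real, spherically symmetric, self-gravitating massless scalar field in a ball with a Dirichlet wall. We prove that trapped spheres form from initial data which are arbitrarily small in $W^{2,p}$ for some $p>2$, and hence in $H^2$. They form after $O(\varepsilon^{-2})$ reflections, where $\varepsilon$ is the amplitude of the data.

Maliborski [1] observed numerically that a spherically symmetric massless scalar field confined by a mirror collapses however small its amplitude $\varepsilon$ is, at a time of order $\varepsilon^{-2}$. This is the flat counterpart of the instability of anti-de Sitter (AdS) space found by Bizoń and Rostworowski [2]. For the Dirichlet mirror the evidence has since been strengthened by a study of the resonant system [3]. For the Neumann mirror later simulations found a threshold amplitude [4].

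The rigorous results known to us concern AdS. Moschidis proved black hole formation for null dust with an inner mirror [5] and for massless Vlasov matter [6], and he has announced in lectures a corresponding result for the scalar field. There the data are small in scale-invariant norms, in which arbitrarily thin pulses cost nothing. Growth of higher Sobolev norms, without collapse, has been proved for a model wave equation [7]. This leaves the question whether data which are small in a classical norm can collapse. We show here that they can, in the Dirichlet cavity of [1].

We use units with $4\pi G=1$ and write
$$ds^2=-e^{2f}du\,dv+r^2g_{S^2},\qquad \mu=\frac{2m}{r}=1-|\nabla r|^2,\qquad w=\frac{\mu}{r(1-\mu)}.$$
The center is $v=u$. The wall is $v=u+1$, where $r=R$ and $\phi=0$.

Radial light rays are labeled by $Y\in[-\frac12,\frac12]$, with the endpoints identified. The $n$th *passage* of the ray $Y$ through the center occurs at $u=v=n-Y$, so rays with larger $Y$ are ahead. A *bounce* consists of an outgoing leg followed by an ingoing leg. We put
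$$(\Lambda,h)=\Big(r_v,\frac{(r\phi)_v}{r_v}\Big)\ \text{ on ingoing legs},\qquad (\Lambda,h)=\Big(-r_u,\frac{(r\phi)_u}{r_u}\Big)\ \text{ on outgoing legs}.$$
Also $q=h-\phi$ and $P=\Lambda\,\partial_Yh$, the derivative being taken along the cone which crosses the leg. The boundary conditions say that $\Lambda$ and $h$ are continuous at the center and at the wall.

In these variables, which go back to Christodoulou [8, 9], the field equations are as follows. On an outgoing cone, in terms of the rays crossing it,
$$r\phi=\int_0^r h\,dr,\qquad 2m=\int_0^r(1-\mu)q^2\,dr.\tag{1}$$
Along each leg,
$$d\log\Lambda=w\,dr,\qquad dh=-wq\,dr.\tag{2}$$
Differentiation gives, forward in time,
$$dP=-\Lambda^2\,\frac{q(q^2-3\mu)}{r^2(1-\mu)}\,|dr|.\tag{3}$$
The function $P$ is continuous at the center and jumps by $\pm2\Lambda^2wq$ at the wall. Along any cone, if $\Lambda'$ belongs to its generator and $q$ to the rays crossing it,
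$$\partial_r\phi=\frac qr,\qquad \partial_r(w\Lambda')=\Lambda'\,\frac{q^2-2\mu}{r^2(1-\mu)}.\tag{4}$$
A leg which crosses the ray $Y'$ has $|dr|=\Lambda'|dY'|$.

The initial datum is the function $r\phi$ of $r\in[0,R]$ on the cone $u=-\frac12$. It is *compatible* if $\phi(R)=0$ and the ingoing and outgoing values of $h$ agree at $r=R$.

For Lipschitz $h$ we have $q=O(r)$ and $\mu=O(r^2)$. The right-hand sides above are then regular at the center and locally Lipschitz in the supremum norm of $(\log\Lambda,h)$. The usual iteration gives a unique solution, which depends continuously on the data in the supremum norm of $(\log\Lambda,h,P)$. It continues as long as $\log\Lambda$, $P$ and $(1-\mu)^{-1}$ are bounded.

**Theorem.** *Let $R=1$. There are constants $p>2$ and $C$, and a sequence of compatible data with $r\phi\in W^{2,\infty}(0,1)$ and*
$$\|r\phi\|_{W^{2,p}(0,1)}\to0,$$
*such that each solution forms a trapped sphere after at most $C\varepsilon^{-2}$ bounces, where $\varepsilon=\|\partial_r(r\phi)\|_{L^\infty}$.*

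Initially $2m/r\le\varepsilon^2\to0$. The scale-invariant exponent is $p=1$. A pulse of width $l$ which is small in $H^2$ has amplitude $o(l^{1/2})$, so the dynamics must amplify it by more than $l^{-1/2}$. We obtain this gain from a self-similar solution of the resonant system, which the true solution follows until $2m/r$ reaches a small fixed value. Finitely many pulses, carried along near the focusing ray, then complete the collapse.

Several ingredients have precedents.

- The effect of a bounce was studied in position space in [10].
- The high-frequency limit of our resonant system is the Wunsch equation. A positivity property similar to the one giving $\gamma<1$ below is used in [11] to prove blow-up for it.
- Self-similar profiles for related equations were found by fixed-point arguments with monotonicity in [12]. The end point of our homotopy is essentially Elgindi's fundamental model [13].
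- The last stage adapts the energy transfer between beams of [5, 6] and the nested bumps of [14].

We begin with the resonant system, in the form it takes on scales much smaller than $R$. A *state* is a pair of functions $Z=(\Lambda,h)$ of $Y\in\mathbb R$, and $x=\int_0^Y\Lambda\,dY$. Let $\bar h$ and $V$ be the mean and variance of $h$, with respect to $dx$, on the interval between $x$ and $y$. Put $q=h(x)-\bar h$. The system is
$$\partial_t\log\Lambda=-b,\quad \partial_th=\mathcal N,\qquad b=\int_{\mathbb R}\frac{V\,dy}{y-x},\quad \mathcal N=\int_{\mathbb R}\frac{Vq\,dy}{y-x}.\tag{5}$$
It implies $\partial_tP=-\Lambda^2S$, where $S=\int q(q^2-3V)(y-x)^{-2}dy$.

To see its origin, note that $\int_0^rq^2dr=rV$ in (1). Hence $\mu\le V$ and $\mu=V(1+O(\sup\mu))$. Thus (5) is the leading part of (2) over one bounce, with $y>x$ and $y<x$ representing the two legs. The errors are estimated in Lemma 5.

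Given an even function $E(Y)$, put $A=E/\Lambda$ and $X=|Y|\Lambda$. We say that a state has *envelope* $E$ if
$$|YP|+\Lambda\,|h(Y)-h(-Y)|\lesssim E\tag{6}$$
and, for $|Y'|\le|Y|$,
$$|Y'/Y|^{C}\lesssim X'/X\lesssim|Y'/Y|^{1/2},\qquad (X'/X)^{0.3}\lesssim A'/A\lesssim(X'/X)^{-0.45}.\tag{7}$$
Primes denote values at $Y'$. In particular $|x|\asymp X$.

**Lemma 1.** *Let a state have envelope $E$, and let $\rho=|y-x|/|x|$. Then*
$$|h(y)-h(x)|\lesssim A\max\{|y/x|^{0.3},|x/y|^{0.45}\},\tag{8}$$
$$|q|+V^{1/2}\lesssim A\min(\rho,\rho^{0.3}),\qquad V\lesssim A_{\rm out}^2,\tag{9}$$
*where $A_{\rm out}$ is taken at the end of the interval farther from $0$. Moreover $|XS|\lesssim A^3$, and $|b|$ is bounded by a multiple of the sum of $A^2$ over the dyadic scales from $|Y|$ upward. For $|Y|/2\le|Y'|\le|Y|$,*
$$|b-b'|\lesssim A^2,\qquad|\mathcal N-\mathcal N'-b(h-h')|\lesssim A^3.\tag{10}$$

*Proof.* Summing (6) over dyadic scales gives (8). The square of this bound is locally integrable, which together with (6) gives (9). The bounds on $b$ and $S$ follow, the latter because $\int^\infty\rho^{0.9-2}d\rho<\infty$.

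For (10), call a crossing $y$ *near* if its label has modulus less than $4|Y|$, and *far* otherwise. For near crossings apply (9) to each term. For far crossings integrate
$$\partial_x\bar h=\frac q{x-y},\qquad\partial_x\frac V{y-x}=-\frac{q^2-2V}{(y-x)^2}$$
from $x'$ to $x$. By (8), $|\int_{x'}^xq^2|\lesssim XA^2\rho^{0.6}$. The two integrands in (10) are therefore bounded by $XA^2\rho^{0.6}(y-x)^{-2}$ and $XA^3\rho^{0.9}(y-x)^{-2}$. ∎

The estimate of the far part of $b-b'$ holds for all $|Y'|\le|Y|$. We now construct the self-similar solution. We write $t=-\tau$.

**Proposition 2.** *There are $\beta\in[0.4,0.5)$, $\gamma\in(0.64,1)$ and $d=(2\gamma-1)/\beta$, with*
$$\gamma>d/2,$$
*and a solution $Z^*=(\Lambda^*,h^*)$ of (5) for $\tau>0$ with the following properties. It has envelope $|Y|^{\beta/2}$, $h^*\to0$ as $|Y|\to\infty$, and $\Lambda^*\asymp\tau^\gamma+|Y|^{\gamma/d}$. For some $\sigma>0$ it is invariant under $(\tau,Y,\Lambda,h)\mapsto(e^\sigma\tau,e^{d\sigma}Y,e^{\gamma\sigma}\Lambda,e^{-\sigma/2}h)$.*

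*Proof.* We first treat the limit of infinite frequency. There $V$ is the mean of a density $\Omega$, and $b$ is its Hilbert transform. We seek $\Omega$ supported in $Y>0$, with $\Lambda=\tau^\gamma e^{\ell_0(\xi)}$ and $\xi=\log(|Y|\tau^{-d})$.

Fix $\beta\in[0.4,0.5)$ and put $d=(2\gamma-1)/\beta$. The unknowns are $\gamma$ and a continuous function $D(\xi)$, with norm
$$|\gamma|+\sup_{\xi\le0}e^{-\beta\xi}|D|+\sup_{\xi\ge0}e^{\xi/4}|D-\gamma|.$$
For a homotopy parameter $\lambda\in[0,1]$ let
$$\ell_0=\frac1d\int_{-\infty}^\xi D,\qquad\Omega=e^{\beta\xi-2\ell_0},\qquad e^s=\int_{-\infty}^\xi e^{\xi+\lambda\ell_0}d\xi,\qquad I=\int_{-\infty}^s\Omega\,ds,$$
and consider the equations
$$\gamma=\int\Omega\,ds,\qquad D=I-\lambda K\Omega,\qquad K\Omega(s)=\int_0^\infty\frac{\Omega(s+l)-\Omega(s-l)}{e^l-1}\,dl.\tag{11}$$
For $\lambda=1$ they say that $\gamma-D={\rm p.v.}\int_0^\infty\Omega(z)(z-y)^{-1}dz$ at $y=e^s$.

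Let $\mathcal O$ be the open set on which $0.64<\gamma<1.01$, the norm is less than $M_0$, and $\inf D/\min(1,e^{\beta\xi})>0$. The right-hand sides of (11) define a compact map on $\bar{\mathcal O}$. Indeed, $\Omega$ is Lipschitz, equals $e^{\beta s}(1+O(e^{\beta s}))$ at $-\infty$, and is of order $e^{-\xi/d}$ at $+\infty$, where $1/d>1/3$.

We show that there are no fixed points on $\partial\mathcal O$ if $M_0$ is large. The constants in this step are independent of $\beta$, $\lambda$ and $M_0$. For a fixed point put $B=\gamma-D$, $\tilde B=\int_{-\infty}^se^{s'-s}B\,ds'$ and $G=d\cdot(ds/d\xi)$. Then
$$G=d+\lambda(\gamma-\tilde B)\ge d,\qquad G\,\Omega_s=(2B-1)\Omega,\qquad G_s=\lambda(\tilde B-B).\tag{12}$$
Since $D\ge0$, we get $\Omega_s\le\beta\Omega$. Consequently
$$\Omega\le\beta I,\qquad K\Omega\le(\beta^{-1}-\pi\cot\pi\beta)\,\Omega,\qquad D\ge(1-\lambda)I+\lambda\pi\cot(\pi\beta)\,\Omega>0.\tag{13}$$

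Integrating (12) gives
$$G\Omega+I=\int_{-\infty}^s\big[(2-\lambda)B+\lambda\tilde B\big]\Omega\,ds'.\tag{14}$$
The operator $K$ is antisymmetric, with symbol $i(\pi\coth\pi\eta-1/\eta)$. At $s=\infty$, (14) therefore becomes
$$\gamma=\gamma^2+\lambda\Phi,\qquad\Phi=\frac1{2\pi}\int\frac{1-\lambda+\lambda\pi\eta\coth\pi\eta}{1+\eta^2}\,|\hat\Omega|^2d\eta.\tag{15}$$
The multiplier lies between $(1+\eta^2)^{-1}$ and $(1+\pi|\eta|)/(1+\eta^2)<2.15$. By (13), $\int\Omega^2ds\le\beta\gamma^2/2$. Thus $0<\Phi<0.54\gamma^2$, and $0.649<\gamma\le1$.

Next, $\Omega\le\frac12$ and $|\Omega_s|\lesssim(1+\sup|B|)\Omega$. Hence $|K\Omega|\lesssim\log(2+\sup|B|)$, and so $B$, $G$ and $\Omega_s/\Omega$ are bounded. From $\Omega\le e^{\beta s}$ we get $D+\ell_0\lesssim e^{\beta s}$, so that $\Omega\asymp e^{\beta s}$ for $s\le0$. In particular
$$\Phi\ge\tfrac12\iint e^{-|s-s'|}\Omega(s)\Omega(s')\,ds\,ds'\ge c_0>0.$$

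To obtain uniform decay, split $\Omega$ in (14) into its parts below and above $s$. The first part contributes at least $I^2$, by the computation leading to (15). The second adds at least $\gamma-I$ to both $B$ and $\tilde B$. Therefore
$$\gamma-I\le1-\gamma+G\Omega/I.$$
Since $\int\Omega\,ds\le1$, there is a bounded $s_0\ge0$ at which $\Omega$ is so small that $\gamma-I+2.5\,\Omega\le0.4$. By (13) this gives $B\le0.4$, and by (12) the inequality persists for $s\ge s_0$. So $\Omega$ and $B$ decay exponentially. It follows that $\Omega\asymp e^{-\xi/d}$ and $B=O(e^{-\xi/3})$. This excludes fixed points on $\partial\mathcal O$.

At $\lambda=0$ the equation for $D$ is of Volterra type. For each $\gamma$ it has one solution, which satisfies $D_\xi=\beta D-D^2/d$ and $D(\infty)=2\gamma-1$. The remaining equation $\gamma=2\gamma-1$ has the simple root $\gamma=1$. Hence the Leray–Schauder degree on $\mathcal O$ is $\pm1$ for every $\lambda$.

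At $\lambda=1$, (15) gives $\gamma\le1-c_0$ for every fixed point. Thus
$$\frac\gamma d=\frac{\beta\gamma}{2\gamma-1}\ge\beta\,\frac{1-c_0}{1-2c_0}.$$
We fix $\beta<\frac12$ so that the right-hand side exceeds $\frac12$.

We now pass to a large finite frequency $\omega$. Put $\theta=\omega\log|Y|$ and $\vartheta=\omega\xi-\theta=-\omega d\log\tau$. Let $\zeta(\xi)$ be a smooth cutoff, equal to $1$ for $\xi\le0$ and to $0$ for $\xi\ge1$. For each sign of $Y$ take
$$\Lambda=\tau^\gamma e^{\ell_0+\ell+\zeta g_1/\omega},\qquad h=|Y|^{\beta/2}F/\Lambda+\tau^{-1/2}\zeta g_2/\omega.$$
The unknowns are:

- the number $\gamma$, and functions $D^\pm(\xi)$ which define $\ell_0^\pm$ as before;
- functions $\ell^\pm,F^\pm$ of $(\xi,\theta)$;
- continuous functions $g_1,g_2$ of $\vartheta$, common to both signs.

Under a shift of the angle by $\pi$, $\ell$ and $g_1$ are unchanged, while $F$ and $g_2$ change sign. The angular means $\langle\ell\rangle$ and $\langle g_1\rangle$ vanish. Put $F_0^+=\sqrt2\cos\theta$ and $F_0^-=0$. We measure $\ell$ and $F-F_0$ in $C^{1/2}(\mathbb R\times S^1)$, with the weight $e^{-\xi/10}$ for $\xi\le0$. The set $\mathcal O$ is defined as before, with positivity imposed on $D^+$.

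Let $B=\tau b$ and $T=\tau^{3/2}\mathcal N$, and let $B_0(\vartheta),T_0(\vartheta)$ be their values at $Y=0$. Put $A_0=e^{\beta\xi/2-\ell_0}$. Then (5) is the fixed-point equation for the following map $\mathcal T_\omega$, whose values are marked by hats:
$$\begin{aligned}&\hat\gamma=\langle B_0\rangle,\qquad d\,\hat g_1'=\hat\gamma-B_0,\qquad d\,\hat g_2'+\hat g_2/2\omega=T_0,\\&\hat D+d\,\hat\ell_\xi=\hat\gamma-B-\zeta(\hat\gamma-B_0)-d\,\zeta'g_1/\omega,\\&d\,\hat F_\xi=A_0^{-1}e^{\hat\ell+\zeta g_1/\omega}\big[T-\zeta T_0-BA_0e^{-\ell-\zeta g_1/\omega}F-d\,\zeta'g_2/\omega\big].\end{aligned}\tag{16}$$
Here $\hat D$ is the angular mean of the right-hand side, and $(\hat\ell,\hat F)\to(0,F_0)$ as $\xi\to-\infty$.

To find the limit $\omega\to\infty$, regard $(e^\ell,e^{-\ell}F)$ at fixed $\xi$ as a periodic state in $\theta$, oriented as $Y$ is. Let $b_{\rm per}$ and $Q_{\rm per}$ be the integrals of $V/(y-x)$ and $V\bar h/(y-x)$ for this state, taken symmetrically at infinity. Define
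$$y=\pm\int_{-\infty}^\xi e^{\xi+\ell_0}\langle e^\ell\rangle\,d\xi,\qquad\Omega(y)=A_0^2\,\langle e^{-\ell}F^2\rangle/\langle e^\ell\rangle.$$

On $\bar{\mathcal O}$ condition (7) holds, because $\beta/2<0.3$ and $1/(2\gamma+2d)<0.42$. Split the integrals in (5) at $\rho=\omega^{-1/2}$ and at a large $\rho_0$. All errors below are relative to $A_0^2$ for $B$ and to $A_0^3$ for the bracket in (16).

- In the first range, freezing $\xi$ produces an error $O(\rho^{1/2})d\rho/\rho$. What remains is the periodic integral, cut off at distance $\omega^{1/2}$.
- In the second range, averaging over $\theta$ replaces $V$ by the mean of $\Omega$ over the interval. It replaces the mean of $|Y|^{\beta/2}F/\Lambda$ by zero, since $\langle F\rangle=0$. The errors in these quantities are $O(\omega^{-1/2})$.
- The third range contributes $O(\rho_0^{-0.1})$, uniformly in $\omega$. For $\xi\le1$ this is the far estimate of Lemma 1 for the differences with $Y=0$, which uses only the size of $h$. For $\xi\ge0$ it follows from the decay of $A_0$.

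The same averaging gives $B_0\to\int\Omega\,dz/z$ and $T_0\to0$. Hence, up to errors $o(A_0^2)$ which are uniform on $\bar{\mathcal O}$,
$$\hat D+d\,\hat\ell_\xi=\hat\gamma-{\rm p.v.}\!\int\frac{\Omega(z)\,dz}{z-y}-A_0^2b_{\rm per},\qquad d\,\hat F_\xi=-A_0^2e^{\hat\ell}Q_{\rm per},\tag{17}$$
while $\hat g_1,\hat g_2\to0$.

We also need a gain of regularity. At fixed time, $q^2+V\lesssim A_0^2\min(1,\omega\rho)$ for $\rho\le\frac12$. Up to smooth terms, the bracket in (16) is the integral of $-V(\bar h-{\rm const})/(y-x)$. The identities in the proof of Lemma 1 then show that this bracket and $B$ are log-Lipschitz in $\theta$ along the lines $\vartheta={\rm const}$, with constants $A_0^3$ and $A_0^2$.

A shift in $\theta$ is a shift along such a line followed by a shift in $\xi$. After integration in $\xi$, therefore, $\hat\ell$ and $\hat F-F_0$ are Lipschitz in $\xi$ and $C^{3/4}$ in $\theta$, uniformly in $\omega$. These norms are $O(e^{\beta\xi})$ at $-\infty$, and both functions converge exponentially at $+\infty$.

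For fixed $\omega$ the functions $\hat D$ are equicontinuous, and $e^{-\beta\xi}\hat D$ converges uniformly at $-\infty$, where the state approaches its leading term. So $\mathcal T_\omega$ is compact. By interpolation it converges uniformly in norm to the map $\mathcal T_\infty$ defined by (17).

To compute the degree of $\mathcal T_\infty$, consider the periodic state $\Lambda=1$, $h=\cos x$. With $l=y-x$ and $\varsigma=2\sin(l/2)/l$,
$$\bar h=\varsigma\cos(x+l/2),\qquad V=\tfrac12(1-\varsigma^2)+\tfrac12l\varsigma\varsigma'\cos(2x+l).$$
After integration by parts, the second harmonic of $b_{\rm per}$ is a multiple of $\int\varsigma^2\cos l\,dl$. The third harmonic of $Q_{\rm per}$ is a multiple of $\int\varsigma^3\cos(3l/2)\,dl$. Both integrals vanish, because the Fourier transforms of $\varsigma^2$ and $\varsigma^3$ are continuous and supported in $[-1,1]$ and $[-\frac32,\frac32]$. By parity, $b_{\rm per}=0$ and $Q_{\rm per}={\rm const}\cdot\sin x$.

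Multiply $b_{\rm per}$ and $Q_{\rm per}$ in (17) by a parameter in $[0,1]$. At a fixed point, $(\ell,F)$ solves a locally Lipschitz ordinary differential equation in $C^{1/2}(S^1)$, with a coefficient $A_0^2$ integrable at $-\infty$. By uniqueness,
$$\ell^\pm=0,\qquad F^-=0,\qquad F^+=\sqrt2\cos\Big(\theta+{\rm const}\int_{-\infty}^\xi A_0^2\Big).$$
Then $(\gamma,D^+)$ solves (11) with $\lambda=1$.

The function $D^-$ does not enter the other equations, and a linear homotopy replaces its equation by $\hat D^-=\hat D^+$. Along this homotopy $D^-$ is nonnegative. Its norm stays bounded, because the original $\hat D^-$ equals $\int\Omega(z)|y|\,z^{-1}(z+|y|)^{-1}dz$.

So for large $M_0$ the degree of $\mathcal T_\infty$ equals that of (11). Consequently $\mathcal T_\omega$ has a fixed point for large $\omega$, close to a fixed point of $\mathcal T_\infty$. In particular $\gamma<1$ and $\gamma>d/2$.

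Repeating the regularity argument with $C^{3/4}$ in place of $C^{1/2}$ shows that $\ell$ and $F$ are Lipschitz. This gives (6). Finally, $\sigma=2\pi/(\omega d)$. ∎

From now on $Z^*$ is fixed, and implicit constants may depend on it. We use a symmetry of (5) to replace $\tau$ by $\tau/\tau_*$ and multiply $h^*$ by $\tau_*^{-1/2}$. Then
$$\Lambda^*\asymp(\tau/\tau_*)^\gamma+|Y|^{\gamma/d},\qquad E^*=\tau_*^{-1/2}|Y|^{\beta/2}.$$
The function $A^2$ is of order $1/\tau$ at $|Y|\asymp(\tau/\tau_*)^d$. It behaves like $X^\beta$ inside this scale and like $X^{-1/(\gamma+d)}$ outside.

We write $Z=Z^*+z$, where $z=(\ell,g)=(\log(\Lambda/\Lambda^*),h-h^*)$. The function $g$ is taken modulo constants and satisfies $g(+\infty)=g(-\infty)$. The norm at time $\tau$ is
$$\|z\|=\sup|\ell|+\sup|Y\Lambda^*\partial_Yg|/E^*.$$
Summation over dyadic scales, from $0$ or from $\infty$, shows that states with $\|z\|\le\frac14$ have envelope $E^*$. Let $U(\tau,\tau')$ be the linearized evolution from $\tau'$ to $\tau$.

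**Proposition 3.** *For arbitrarily small $\kappa>0$ there are $\kappa_-<\kappa<\kappa_+$ and finite-rank projections $\Pi(\tau)$, commuting with $U$, such that*
$$\|U(\tau,\tau')(1-\Pi)\|\lesssim(\tau'/\tau)^{\kappa_-}\ \ (\tau\le\tau'),\qquad\|U(\tau,\tau')\Pi\|\lesssim(\tau'/\tau)^{\kappa_+}\ \ (\tau\ge\tau').$$
*The flow of (5) over unit time differs from its linearization by $O(\|z\|^2/\tau)$, and from one Euler step by $O(\tau^{-2})$.*

*Proof.* Written as integrals over labels, the expressions (5) are holomorphic in complex $z$ of small norm, and the proof of Lemma 1 applies to them. The vector field is thus holomorphic and $O(1/\tau)$ on a fixed ball. It preserves the condition at infinity by (10). This proves the last statement.

Differentiating the integrands shows that $b$ and $XS/A$ are Lipschitz in $\log|Y|$, with constant $O(A^2)$. Both tend to zero at infinity. At the origin they tend to $b(0)$ and $0$, at a power rate. By the Cauchy estimates and the Arzelà–Ascoli theorem, their linearizations $\delta b$ and $X\delta S/A$ are compact operators into $L^\infty$.

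The linearized equations are
$$\partial_t\ell=-\delta b,\qquad\partial_t\,\delta P=2\ell\,\partial_tP^*-\Lambda^{*2}\delta S.$$
Without $\delta b$ and $\delta S$ they generate a uniformly bounded evolution, because $|YP^*|\lesssim E^*$. The condition on $g$ at infinity has codimension one and does not affect the essential spectrum.

By Duhamel's formula, the evolution over one period $\sigma$, followed by the rescaling, has essential spectral radius at most $1$. Choose $\kappa$ so that its spectrum misses the circle of radius $e^{\kappa\sigma}$. Let $\Pi$ be the spectral projection for the exterior of this circle, transported by $U$. ∎

We return to the Einstein equations. The next lemma is the counterpart of Lemma 1 for a full bounce. An outgoing cone meets rays heading for two consecutive passages, and we impose (6) and (7) separately on these two groups. On ingoing legs we put
$$\rho=r/X,\qquad\mathfrak e=A^2\min(1,\rho^{-1/20}).$$

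**Lemma 4.** *Suppose that on every outgoing cone up to a given one the ingoing rays have envelope $E$, with $A\asymp\tau_*^{-1/2}$ and $X\asymp1$ at $|Y|=\frac12$. Suppose also that $\mathfrak e$ is small. Then $\mu\lesssim\sup\mathfrak e$.*

*Follow a ray from a passage, or from the initial cone, to a point of its next ingoing leg. Let $\bar{\mathfrak e}$ be the sum of the values of $\mathfrak e$ at the two ends. Then the increments satisfy*
$$|Y\Delta P|+\big|\Delta[\Lambda(h(Y)-h(-Y))]\big|\lesssim E\,\bar{\mathfrak e},\qquad\big|\Delta\log(\Lambda/\Lambda')\big|\lesssim\bar{\mathfrak e}\tag{18}$$
*for $|Y|/2\le|Y'|\le|Y|$. The two rays of a pair are taken on a common cone, or both at radius $\lesssim X$.*

*Proof.* By (1), $\phi=\bar h$ and $\mu\le V$ for the part of the cone between its vertex and the given point. So (8) and (9) apply. They remain valid if this part meets both groups of rays. Indeed, the mean square oscillation of $h$ over the second group is $\lesssim\tau_*^{-1}\lesssim A^2\rho^{0.6}$.

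The label of largest modulus in this part has $\rho\lesssim1$. Hence $\mu\lesssim\sup\mathfrak e$, and we may assume $\mu\le10^{-3}$.

On an ingoing leg (9) holds with the current $A$ and $X$. On an outgoing leg it holds with their values at the vertex. This is because, by (2), $h$ relaxes toward $\phi$, so that $|h-h|_{r=0}|\le\sup|\phi-h|_{r=0}|$.

On both legs $\Lambda$ increases with $r$. On an outgoing leg it increases by at most a factor $C(1+\rho)^{0.01}$. Therefore (3) gives
$$|Y\,dP|\lesssim EA^2\min(\rho^2,\rho^{-0.08})\,|dr|/r,$$
where $A$ and $X$ may be replaced by their values at the inner end of the leg. This integrates to $E\bar{\mathfrak e}$. The jump at the wall obeys the same bound.

For pairs, compare the two rays at equal $u$ on ingoing legs and at equal $v$ on outgoing legs. Near crossings change $\log\Lambda$ by $O(A^2)$ and $h$ by $O(A^3)$, for each ray separately. The same holds for the stretch at the wall, of length $\lesssim X\rho^{0.01}$, which only one ray has covered.

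For far crossings use (4) as in Lemma 1. The term $w(h-h')$ in the equation for the difference is canceled by the factor $\Lambda$. On ingoing legs the estimate is that of Lemma 1.

On outgoing legs, apply (8) on the cone of an intermediate ray $Y''$. That ray has $|q|\lesssim A[(X/X'')^{0.45}+\rho^{0.3}]$, and its $\Lambda$ is at most $C(r/X'')^{0.01}$ times the central value. Summing over dyadic $Y''$ gives $\int q^2dr\lesssim XA^2\rho^{0.61}$ between the two rays. The resulting integrands obey the bound displayed above. ∎

We can now choose the data. Since $\gamma>d/2$, we can fix $p>2$ and $\nu\in(0,0.4)$ such that
$$(1+\nu)\,[\,d(p-1)-p\gamma\,]+\nu\gamma(2p-1)<0.\tag{19}$$
Fix $\kappa<\nu/20$ as in Proposition 3. Fix also a nonzero smooth function $\chi$ supported in $(1,2)$.

The remaining parameters are chosen in this order: $\delta$ small, then $a$, $J$, $L$ and the integer $\tau_0$ large. Constants in $\lesssim$ and $O(\cdot)$ are independent of these five parameters. The letter $C'$ denotes constants which may depend on $\delta$, $a$ and $J$. Put
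$$\begin{gathered}\alpha=a^{-3},\quad\tau_*=\tau_0^{1+\nu},\quad\tau_n=\tau_0-n,\quad\tau_N=\lceil\delta^{-2}\rceil,\quad Y_c=(\tau_N/\tau_*)^d,\\ Y_0=\delta^{40}Y_c,\qquad Y_j=L^{-j}Y_0,\qquad Y_j^*=L^{1/2}Y_j\quad(1\le j\le J).\end{gathered}$$
The *window* is $Y_0\le|Y|\le\frac14$. *Zone* $j$ is $Y_{j+1}^*\le|Y|\le Y_j^*$ for $j<J$, and $|Y|\le Y_J^*$ for $j=J$.

The data depend on finitely many parameters:
$$z\in{\rm Ran}\,\Pi(\tau_0),\quad\|z\|\le\delta(\tau_N/\tau_0)^\kappa,\qquad C_J^{-1}\le c_j/E^*(Y_c)\le C_J.\tag{20}$$
The constant $C_J$, of type $C'$, is fixed at the end of the proof.

- On the window the data are $Z^*(\tau_0)+z$.
- For $|Y|<Y_0$ we take $\Lambda=\Lambda(Y_0)$. There $h$ is the linear interpolant between $\pm Y_0$, plus the pulses $\sum_j(c_j/\Lambda)\chi(Y/Y_j)$.
- For $|Y|>\frac14$ we take $\Lambda=\Lambda^*(\tau_0)$, with $h$ constant on $[\frac14,\frac12]$ and linear on $[-\frac12,-\frac14]$.

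The value $h(-\frac12)$ is fixed by requiring it to equal the outgoing value at the wall. By (2) this is a contraction with constant $O(\tau_*^{-1})$. Finally we add a constant to $h$ to make $\phi(R)=0$. The radius $R=\int\Lambda\,dY$ is comparable to $1$, and we rescale it to $1$ at the end.

We will use the envelope
$$E=E^*+\sum_{j=1}^Jc_j\,\psi(|Y|/Y_j),\qquad\psi(t)=\min(t,1/t)^{1/4}.$$
For large $L$ we have $E\le2E^*$ on $|Y|\ge Y_0$.

Let $\Lambda_n(Y)$ be the value of $\Lambda$ at passage $n$. The amplitude of the $j$th pulse is measured by
$$a_j(n)=c_j/\Lambda_n(Y_j^*).$$

We also define states $Z_n=Z^*(\tau_n)+z_n$ which agree on the window, up to a constant in $h$, with the true values at passage $n$. To obtain $Z_n$, evolve $Z_{n-1}$ by (5) for unit time and add the discrepancy on the window. For $n=0$, start from $Z^*(\tau_0)+z$ instead.

The discrepancy is extended outside the window as follows. Its $\ell$-component is extended by zero. Its $g$-component is interpolated linearly on $|Y|\le Y_0$, and on $\frac14\le|Y|\le\frac12$ it is brought linearly to the mean of its two boundary values. This extension is bounded in terms of $\sup|\ell|$ and the quantities in (6). We write
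$$z_0=z+\mathcal E_0,\qquad z_n=U(\tau_n,\tau_{n-1})z_{n-1}+\mathcal E_n.$$

The *events* are the passages $n\le N$ of the rays $Y_j^*$, where $a_j(n)$ becomes known, and the passages $n<N$ of the ray $-\frac14$, where $z_n$ becomes known. To each event we attach one of the following checks:
$$\|z_n\|\le\delta(\tau_N/\tau_n)^\kappa,\qquad\sum_{i\le n}a_j(i)^2\le\alpha\ \ \text{if }(j,n)\ne(J,N),\qquad a_J(N)\le a.\tag{21}$$
The last cone which we consider is $u_1=N-a^{100}Y_J$. Let $V_\chi(s)$ be the variance of $\chi$ on $[0,s]$, and put $k_0=\int_0^\infty V_\chi\,ds/s>0$.

**Lemma 5.** *Suppose that all checks up to some event hold with their right-hand sides doubled. Then the solution exists up to the next event, or up to $u_1$ if there is none, and it satisfies the hypotheses of Lemma 4. The same holds up to the first event. The quantities known by then satisfy*
$$\|\mathcal E_0\|\lesssim\tau_0^{-1},\qquad\|\mathcal E_n\|\lesssim\delta^2\tau_n^{-1}(\tau_N/\tau_n)^\kappa\quad(n\ge1),\tag{22}$$
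$$a_1(n)=c_1l_n(\tau_*/\tau_n)^\gamma,\qquad a_{j+1}(n)=\frac{c_{j+1}}{c_j}\,a_j(n)\exp\sum_{i\le n}k_j(i)\,a_j(i)^2,\tag{23}$$
*where $l_n\asymp1$ and $k_0/2\le k_j(i)\le2k_0$.*

*Proof.* We argue by continuity in $u$. Let $\#(Y,Y')$ be the number of the $Y_j$ between $|Y|$ and $|Y'|$. We assume (6), with a fixed constant well above that of the data and of the states near $Z^*$. On ingoing legs leading to passage $n$ we assume further that:

- $|\log(\Lambda/\Lambda^*(\tau_n))|\le1$ for $|Y|\ge Y_0$;
- $|\log(\Lambda/\Lambda')|\le1+\#(Y,Y')$ for $|Y|,|Y'|\le Y_0$ on a common cone;
- $|\log(\Lambda/\Lambda_n(Y_j^*))|\le1$ in zone $j$, once the ray $Y_j^*$ has reached the center.

For large $L$ these imply (7), with constants independent of the parameters.

Let $W(Y)$ be the sum of $A^2$ over the completed passages of the ray $Y$, plus the current value of $\mathfrak e$. We claim that
$$W\lesssim(|Y|/Y_c)^{1/3}+\alpha\sum_j\psi(|Y|/Y_j)\qquad\text{for }|Y|\le Y_0.\tag{24}$$
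The term $E^*$ contributes $\lesssim e^{2\#(Y,Y_0)}(|Y|/Y_c)^\beta$, since $2\gamma>1$. In its own zone, pulse $j$ contributes $\lesssim\alpha\psi^2$ by (21).

The last leg of pulse $J$ is an exception, but there $u\le u_1$. With $t=|Y|/Y_J$, this leg contributes
$$\lesssim a^2\psi^2\min\big(1,(t/a^{100})^{1/20}\big)\le\alpha\psi.$$

Outside its zone, pulse $j$ contributes at most $C'\psi^2$, where $\psi\le L^{-1/8}$. Its current leg, before $Y_j^*$ has arrived, contributes at most $C'L^{-1/40}\psi$. Both are at most $\alpha\psi$ for large $L$. This proves (24).

Lemma 4 therefore applies. The sum of $W$ over the dyadic scales between $Y$ and $Y'$ is $\lesssim\delta+\alpha(1+\#(Y,Y'))$. Thus (18) improves all the assumptions on $|Y|\le Y_0$. In zone $j$ it gives, more precisely,
$$\Lambda=\Lambda_n(Y_j^*)(1+O(\alpha)),\qquad YP=c_j\,t\chi'(t)+O(\alpha E),\qquad t=Y/Y_j,\tag{25}$$
where the first relation holds once $Y_j^*$ has arrived.

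On the window, (9) and (18) bound the increments during one bounce by $O(1/\tau_n)$. So the check on $z_{n-1}$ improves the assumptions there. This also gives the bound on $\mathcal E_0$. For $|Y|>\frac14$ the increments over all bounces sum to $O(\tau_0/\tau_*)$.

To continue the solution we also need $P$ to be bounded near $Y=0$, which (6) does not give. By (6), $h$ is Hölder continuous with exponent $\beta/2$. Then (3) bounds the increment of $P$ in one bounce by a multiple of
$$1+\int_0^R\min(\|P\|_\infty^3r,\ r^{3\beta/2-2})\,dr\lesssim1+\|P\|_\infty^{1/2}.$$
The multiple may depend on all the parameters, but this suffices to exclude blow-up.

To prove (22), we compare the true bounce with the right-hand side of (5) at $Z_{n-1}$. We do so crossing by crossing, at equal labels $Y'$. There are three sources of error.

First, on all cones involved, the window rays have the same $\Lambda$, $P$ and $h(Y)-h(-Y)$ as $Z_{n-1}$, up to relative errors $O(1/\tau_n)$. The last two are measured against the envelope. Errors of the same relative size arise from $\Lambda'$, from $\mu/V$ and $1-\mu$ on cones with vertex in the window, and from replacing $h$ by its central value on the outgoing leg. Together they change each integrand in Lemma 4 by $O(1/\tau_n)$ times its bound.

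Second, the labels $|Y'|<Y_0$ occupy a length $\lesssim X_0=X(Y_0)$ and obey an envelope in both problems. By (8), they change a mean ($i=1$) or a variance ($i=2$) over a length $r\gtrsim X$ by
$$\lesssim(X_0/r)\,A^i\,\big[(X/X_0)^{0.45}+\rho^{0.3}\big]^i.$$
Their share in the integral of $q^2$ between two rays is $\lesssim(X_0/X)^{0.09}$ times its bound. Crossings with these labels themselves contribute $\lesssim A^2X_0/X$. The total error from this source is $\lesssim A^2(X_0/X)^{1/20}$.

Third, crossings beyond $|Y'|=\frac14$ and the wall contribute $\lesssim A^2X^{1/20}+\tau_*^{-1}$.

Using the form of $A^2$ and Proposition 3, we obtain
$$\|\mathcal E_n\|\lesssim\frac1{\tau_n}\Big[\|z_{n-1}\|^2+\frac1{\tau_n}+\delta^2\Big(\frac{\tau_N}{\tau_n}\Big)^{d/20}+\Big(\frac{\tau_n}{\tau_*}\Big)^{1/20}\Big].$$
Since $\kappa<\min(d,\nu)/20$, this gives (22) for large $\tau_0$.

The first formula in (23) follows from the bounds on $\Lambda$. The second says that, during the bounce leading to passage $n$, the decrease of $\log\Lambda$ on $Y_{j+1}^*$ exceeds that on $Y_j^*$ by $k_j(n)a_j(n)^2$. We prove this by induction on $j$.

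We have $a_j(n-1)\lesssim a_j(n)$. This holds for $j=1$, and the preceding steps of the induction only increase $a_j(n)/a_j(n-1)$. At the scales $L^{\pm1/4}Y_j$, and from there to the edges of zone $j$, the value of $A$ is at most $C'L^{-1/16}a_j(n)$.

Consider first the crossings with $|Y'|\ge4Y_j^*$. By the far estimate in Lemma 4, their contributions to the two rays differ by $o(1)a_j(n)^2$ as $L\to\infty$. The remaining crossings of $Y_j^*$ contribute $o(1)a_j(n)^2$. So do the remaining crossings of $Y_{j+1}^*$, except those with $L^{-1/4}\le|Y'|/Y_j\le L^{1/4}$.

For these crossings on the ingoing leg, (25) and (9) give
$$\mu=a_j(n)^2\big[V_\chi(s)+O(\alpha)\psi(s)^2+O(C'L^{-c})\big],\qquad s=\frac r{\Lambda_n(Y_j^*)Y_j},$$
for some $c>0$. Integration against $dr/r$ yields $(k_0+O(\alpha)+o(1))\,a_j(n)^2$.

On the outgoing leg the crossed rays have $Y'<0$, where $\chi$ vanishes. By (25) they contribute $(O(\alpha^2)+o(1))\,a_j(n-1)^2$. This proves (23). ∎

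*Proof of the Theorem.* We select the parameters (20) by Brouwer's theorem.

For each event choose a continuous function of the parameters, with values in $[0,1]$. It equals $1$ if all earlier checks hold, and $0$ unless they all hold strictly with doubled right-hand sides. Lemma 5 and continuous dependence allow this to be done inductively.

Use these functions to interpolate between the true values of $(\mathcal E_n,l_n,k_j(n))$ and $(0,1,k_0)$. The modified quantities are continuous on the whole parameter set. They obey the bounds of Lemma 5.

From the modified quantities we define new parameters. The first is
$$\hat z=-\sum_{n<N}U(\tau_0,\tau_n)\Pi\,\mathcal E_n.$$
The sequence generated from $\hat z$ is
$$z_n=\sum_{i\le n}U(\tau_n,\tau_i)(1-\Pi)\mathcal E_i-\sum_{n<i<N}U(\tau_n,\tau_i)\Pi\,\mathcal E_i.$$
By (22) and Proposition 3, $\|z_n\|\lesssim\delta^2(\tau_N/\tau_n)^\kappa$, and likewise $\|\hat z\|\lesssim\delta^2(\tau_N/\tau_0)^\kappa$. For small $\delta$ the first check in (21) and the first condition in (20) hold.

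Next we choose $\hat c_1,\dots,\hat c_J$ successively, so that the sequences generated by (23) satisfy
$$\sum_{n\le N}a_j(n)^2=\alpha\quad(j<J),\qquad a_J(N)=a.$$
Then $\hat c_1\asymp\alpha^{1/2}E^*(Y_c)$ and $a_1(N)^2\gtrsim\alpha/\tau_N$.

Let $O_j=a_j(N)^2/\sum_{n<N}a_j(n)^2$. By (23),
$$O_{j+1}\ge O_j\,e^{k_0a_j(N)^2},\qquad a_j(N)^2=\frac{\alpha\,O_j}{1+O_j}\qquad(j<J).$$
So $O_j$ grows at least geometrically, at a rate depending only on $\alpha$ and $\tau_N$. We fix $J$ so that $O_J\ge a^2/\alpha$. Then $\sum_{n<N}a_J(n)^2\le\alpha$, and these sequences pass all the checks.

The ratios $\hat c_{j+1}/\hat c_j$ are bounded above and below independently of $L$, $\tau_0$ and $C_J$. This fixes $C_J$. We have thus defined a continuous map of the compact convex set (20) into itself, and it has a fixed point.

At the fixed point, suppose that the true solution has passed all checks before some event. Then no quantity has been modified up to and including that event. The true value therefore equals the generated one, and it passes the next check. By induction the solution exists up to $u_1$, and $a_J(N)=a$.

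On the cone $u_1$, whose vertex has label $a^{100}Y_J$, (25) shows that
$$h=a\chi(Y/Y_J)+{\rm const}+\text{remainder}\qquad\text{for }Y_J\le Y\le a^{100}Y_J.$$
The remainder has total variation $O(a\alpha)=O(a^{-2})$. We now use two theorems of Christodoulou on solutions of bounded variation.

First [9], if the total variation of $\partial_r(r\phi)$ on an outgoing cone is below a universal constant, the solution is regular in the whole domain of dependence. Hence no singularity forms ahead of the ray $2Y_J$.

Second [15], consider two spheres of radii $r_1<r_2$ on an outgoing cone with vertex at the center. Put $\delta_0=r_2/r_1-1$ and $\eta_0=2(m_2-m_1)/r_2$. There are universal constants $C_0,C_1>0$ such that, if
$$\delta_0\le C_0,\qquad\eta_0>C_1\delta_0\log(1/\delta_0),$$
then the outer sphere, moving inward, meets an apparent horizon before the inner one reaches the center. A trapped region lies to the future of this horizon.

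We take the spheres with labels $2Y_J$ and $Y_J$. Then $\delta_0\asymp a^{-100}$. Between them $q=a\chi+O(a^{-2})$ and $\mu$ is small, so (1) gives $\eta_0\asymp a^2\delta_0$. The criterion holds for large $a$. The domain of dependence involved does not meet the wall. Thus a trapped sphere forms at the $N$th bounce.

It remains to estimate the data as $\tau_0\to\infty$, with all other parameters fixed. Initially $\Lambda\gtrsim(\tau_0/\tau_*)^\gamma$, and $|P|$ is bounded by a constant times $\tau_*^{-1/2}\max(|Y|,Y_0)^{\beta/2-1}$. Since $Y_0={\rm const}\cdot\tau_*^{-d}$,
$$\int|\partial_r^2(r\phi)|^p\,dr=\int|P|^p\Lambda^{1-2p}\,dY\le{\rm const}\cdot\tau_*^{\,d(p-1)-p\gamma}\,(\tau_*/\tau_0)^{\gamma(2p-1)}.$$
This tends to zero by (19).

The oscillation of $h$ is $O(\tau_0^{-1/2})$, because the pulses have initial amplitude at most $C'\tau_0^{-\gamma}$. Since $\int h\,dr=0$, we get $\varepsilon\lesssim\tau_0^{-1/2}$. The lower-order terms of the norm therefore tend to zero, and $N<\tau_0\lesssim\varepsilon^{-2}$. ∎

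By the Raychaudhuri equation, $r$ decreases throughout the future of a trapped sphere. No signal from it reaches the wall, so these solutions contain black holes. This establishes the existence part of the conclusion of [1], on the observed time scale, in a norm which controls two derivatives of the field.

The theorem does not show that collapse is generic, or that it occurs for data small in $C^\infty$. Our data have two bounded derivatives, and they are selected by finitely many conditions. The margin $p-2$ comes from the positive term $\Phi$ in (15), and we have not estimated it.

Finally, the Dirichlet condition is used in an essential way. At a Neumann wall $h$ is replaced by $2\phi-h$, so the jump of $P$ is linear in the amplitude rather than cubic, and Lemma 4 fails. This is the dispersion to which the threshold found in [4] is attributed. Whether small $H^2$ data can collapse in the Neumann cavity remains open.
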